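\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\grm{{\mathfrak m}}\def\grM{{\mathfrak M}}\def\grS{{\mathfrak S}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\def\E{{\mathbb E}}\def\Prob{{\mathbb P}}

\begin{document}
\title[Weyl sums and fractional integration]{Weyl sums, discrete fractional integration\\ and the Waring--Goldbach problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\ell^p$-improving inequalities for averages along the $k$-th powers control mean values of Weyl sums whose variables need not be smooth. The sharp inequality was conjectured by Stein and Wainger, and the solution of their problem has just been announced by Huang and Yu. With this inequality as input, our theorems give the asymptotic formula in Waring's problem with $4k\log k+k$ variables, and the bound $H(k)\ll k(\log k)^{2/3}(\log\log k)^{1/3}$ in the Waring--Goldbach problem. The earlier bounds have orders $k^2$ and $k\log k$, respectively.
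\end{abstract}

\maketitle

\section{Introduction}
Since the work of Vaughan \cite{Vau1989}, progress on the number $G(k)$ in Waring's problem has come from restricting the variables to smooth numbers. That theory now has nearly optimal major arc estimates \cite{BW2024}, and it has recently led Chow and Dietmann \cite{CD} to the bound $G(k)\ll k$ (see also \cite{DW}). Two classical problems have not shared in these gains. In the asymptotic formula every integer has to be counted, and in the Waring--Goldbach problem no variable can be factorised. The number of variables needed has order $k^2$ in the first problem and $k\log k$ in the second. We show here that an inequality from discrete harmonic analysis can take the place of factorisation, and that its sharp form lowers both orders of magnitude.

Fix an integer $k\ge 3$, write $e(z)={\rm e}^{2\pi{\rm i}z}$, and put
\[
f(\alpha;X)=\sum_{1\le x\le X}e(\alpha x^k).
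\]
When $\psi:\mathbb Z\to\mathbb C$ has finite support, define
\[
(A_X\psi)(n)=\sum_{1\le x\le X}\psi(n-x^k).
\]
We call a real number $\kappa\ge k$ an \emph{improving exponent} for $k$ if, for each $\eps>0$, and uniformly in $\psi$ and $X\ge 1$, one has
\begin{equation}\label{1.1}
\|A_X\psi\|_2\ll X^{1-k/(2\kappa)+\eps}\|\psi\|_{2\kappa/(\kappa+1)}.
\end{equation}
A point mass shows that \eqref{1.1} fails when $\kappa<k$.

Inequalities of this type arise in the study of the discrete fractional integrals
\[
(I_\lambda\psi)(n)=\sum_{x=1}^\infty x^{-\lambda}\psi(n-x^k)\qquad (0<\lambda<1).
\]
The conjecture of Stein and Wainger (see \cite{SW,Pie}) asserts that $I_\lambda$ is bounded from $\ell^p(\mathbb Z)$ to $\ell^q(\mathbb Z)$ when
\[
1/q\le 1/p-(1-\lambda)/k,\qquad 1/q<\lambda,\qquad 1/p>1-\lambda .
\]
Since $|A_X\psi|\le X^\lambda I_\lambda|\psi|$, the case $q=2$, $p=2k/(k+1)$, $\lambda=\frac12+\eps$ gives
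\begin{equation}\label{1.2}
\|A_X\psi\|_2\ll X^{1/2+\eps}\|\psi\|_{2k/(k+1)},
\end{equation}
which says that $k$ itself is an improving exponent. In a preprint of this month, Huang and Yu \cite{HY} announce the complete determination of the mapping properties of $I_\lambda$, together with the sharp bounds for the finite averages, for every $k\ge 4$. The only case that concerns us is \eqref{1.2}.

It is well known that mean value estimates for $f(\alpha;X)$ imply inequalities such as \eqref{1.1} (see \cite{SW,Pie,HKLMY}). In \S2 we prove an implication in the other direction.

\begin{theorem}\label{theorem1.1}
Let $\kappa$ be an improving exponent for $k$. Then, for each natural number $s$, one has
\[
\int_0^1|f(\alpha;X)|^{2s}\d\alpha\ll X^{2s-k+\Delta_s+\eps},\quad\text{where}\quad \Delta_s=k(1-1/\kappa)^s.
\]
\end{theorem}

When $\kappa=k$, these exponents decay at the rate familiar from diminishing ranges, and from Vaughan's iteration for smooth numbers \cite{Vau1989}, although here the variables are unrestricted. For small $s$ the bound is then $O(X^{s+s(s-1)/(2k)+\eps})$, which is close to the diagonal contribution.

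Let $R_{s,k}(n)$ be the number of representations of $n$ as the sum of $s$ positive $k$-th powers, and let $\grS_{s,k}(n)$ be the usual singular series. We write $\widetilde G(k)$ for the least integer such that, whenever $s\ge\widetilde G(k)$, one has
\[
R_{s,k}(n)=\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\grS_{s,k}(n)n^{s/k-1}+o(n^{s/k-1}).
\]

\begin{theorem}\label{theorem1.2}
Let $\kappa$ be an improving exponent for $k$. Then
\[
\widetilde G(k)\le 2\kappa\log(k^2/2)+2k.
\]
\end{theorem}

For comparison, the main conjecture in Vinogradov's mean value theorem \cite{BDG,Woo2019} leads to $\widetilde G(k)\le k^2-k+O(\sqrt k)$, as shown in \cite{Bou} and \cite[\S14]{Woo2019}.

Our principal result concerns primes, which we denote by $\varpi$. Define $\theta=\theta(\varpi)$ by $\varpi^\theta\|k$. Put $\gamma(\varpi)=\theta+2$ when $\varpi=2$ and $\theta>0$, and $\gamma(\varpi)=\theta+1$ otherwise. Let $K$ be the product of $\varpi^{\gamma(\varpi)}$ over the primes with $(\varpi-1)\mid k$. Then $H(k)$ is the least $s$ such that every large integer $n\equiv s\pmod K$ is the sum of $s$ $k$-th powers of primes. Hua \cite{Hua} proved that $H(k)\le (4+o(1))k\log k$, and the sharpest published bound for large $k$, due to Kumchev and Wooley \cite{KW2017}, is
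\[
H(k)\le (4k-2)\log k-(2\log 2-1)k-3 .
\]
Even when $\kappa=k$, Theorem \ref{theorem1.1} recovers only the same leading term. To go further requires a different argument, which occupies \S\S3--5.

\begin{theorem}\label{theorem1.3}
There is an absolute constant $C$ with the following property. Whenever $\kappa$ is an improving exponent for $k$, and $M$ is an integer with $2\le M\le k/2$, one has
\[
H(k)\le C\bigl(M^{-1}k\log k+\kappa M^2\log M\bigr).
\]
\end{theorem}

In particular, improving exponents of size $o(k\log k)$ give $H(k)=o(k\log k)$. The sharp exponent has the following consequences.

\begin{corollary}\label{corollary1.4}
Let $k\ge 4$, and grant the estimate \eqref{1.2}. Then
\[
\widetilde G(k)\le 4k\log k+(2-\log 4)k
\]
and, with an absolute implicit constant,
\[
H(k)\ll k(\log k)^{2/3}(\log\log k)^{1/3}.
\]
\end{corollary}

The status of these statements should be made plain. Theorems \ref{theorem1.1}, \ref{theorem1.2} and \ref{theorem1.3} are proved here from results in the refereed literature. The estimate \eqref{1.2} is not proved here. For it we rely on the announcement \cite{HY}, whose argument we have not checked, and the bounds in Corollary \ref{corollary1.4} depend on it. The improving exponents in the refereed literature have order $k^2$, and with these our theorems do not improve the known bounds for $\widetilde G(k)$ or $H(k)$.

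We now outline the proof of Theorem \ref{theorem1.3}. In the classical method, a variable of size $X$ is followed by one of size $X^{1-1/k}$. We pass instead to $X^{1-M/k}$, and so use about $M$ times fewer variables. Such sparse ranges no longer bound the number of points at which the associated exponential sums are simultaneously large. They do force any set $\Gamma$ of such points to have nearly maximal additive energy of some order $r$, where $r$ is bounded in terms of $M$ alone. There is then a dense set of integers whose Fourier transform, with suitable weights, is large on $\Gamma$. We apply the iteration behind Theorem \ref{theorem1.1} to this set, in place of a single point. The number of steps required falls from order $\kappa\log k$ to order $\kappa\log r$.

Two ideas in this argument have precedents. That sets of large values have large additive energy is an established principle (see \cite{Shk}, for example). The use of exponential sums of bounded effective degree to cover $M$ steps at once is modelled on the Gram matrix argument of Chow and Dietmann \cite{CD}, itself a relative of the Hal\'asz--Montgomery method \cite{Mon}. They count large values in $p$-adic fibres, whereas we compare additive energies at successive archimedean scales.

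Throughout, $P$ and $X$ are large. Statements involving $\eps$ are asserted for every $\eps>0$. Unless described as absolute, implicit constants may depend on $\eps$, $k$, $\kappa$, $M$ and the orders of the moments involved, but not on any coefficients or sets. For a real number $\xi$, we write $\|\xi\|$ for its distance to the nearest integer.

\section{An iterative mean value estimate}
We establish Theorem \ref{theorem1.1} in a more general form, which is needed in \S5.

\begin{lemma}\label{lemma2.1}
Let $\kappa$ be an improving exponent for $k$, let $s\in\mathbb N$, and let $\mathscr B$ be a finite non-empty set of integers. Then
\[
\int_0^1\biggl|\sum_{n\in\mathscr B}e(\alpha n)\biggr|^2|f(\alpha;X)|^{2s}\d\alpha\ll X^{2s-k+\eps}|\mathscr B|^2\bigl(X^k/|\mathscr B|\bigr)^{(1-1/\kappa)^s}.
\]
\end{lemma}

\begin{proof}
When $\psi$ is non-negative, finitely supported and not identically zero, put
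\[
\mathscr D(\psi)=X^k\|\psi\|_2^2/\|\psi\|_1^2 .
\]
We have $\|A_X\psi\|_1=\lfloor X\rfloor\|\psi\|_1$, and H\"older's inequality gives
\[
\|\psi\|_{2\kappa/(\kappa+1)}\le\|\psi\|_1^{1/\kappa}\|\psi\|_2^{1-1/\kappa}.
\]
It follows from \eqref{1.1} that
\[
\mathscr D(A_X\psi)\ll X^{k-k/\kappa+\eps}\bigl(\|\psi\|_2^2/\|\psi\|_1^2\bigr)^{1-1/\kappa}=X^\eps\mathscr D(\psi)^{1-1/\kappa}.
\]
By induction, therefore,
\[
\mathscr D(A_X^s\psi)\ll X^\eps\mathscr D(\psi)^{(1-1/\kappa)^s}.
\]
Take $\psi$ to be the indicator function of $\mathscr B$. Then $\mathscr D(\psi)=X^k/|\mathscr B|$ and $\|A_X^s\psi\|_1\le X^s|\mathscr B|$. By Parseval's identity the integral in the lemma is $\|A_X^s\psi\|_2^2$, and the conclusion follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Apply Lemma \ref{lemma2.1} with $\mathscr B=\{0\}$.
\end{proof}

\section{Auxiliary estimates near the origin}
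No improving exponent is used in this section or the next. We fix an integer $M$ with $2\le M\le k/2$, and write
\begin{equation}\label{3.1}
m=12M^2,\qquad h(\beta)=\sum_{X<x\le 2X}e(\beta x^k).
\end{equation}
For $|\beta|\le X^{M-k}$, the sum $h(\beta)$ admits estimates whose exponents depend on $M$ but not on $k$.

\begin{lemma}\label{lemma3.1}
When $|\beta|\le X^{M-k}$, one has
\[
h(\beta)\ll X(1+X^k|\beta|)^{-1}+X^{1-1/m}.
\]
\end{lemma}

\begin{proof}
We may suppose that $\beta>0$, and write $X^k\beta=X^\tau$. When $\tau\le 1/2$, the Kusmin--Landau inequality and the trivial estimate give the first term. Otherwise put $l=\lceil\tau\rceil+2$, so that $3\le l\le 2M\le k$ and $\tau/l\ge 1/6$. The $l$-th derivative of $\beta x^k$ has order $\Lambda=X^{\tau-l}$ on $[X,2X]$. By the derivative estimate of Heath-Brown \cite[Theorem 1]{HB},
\[
h(\beta)\ll X^{1+\eps}\Bigl(\Lambda^{\frac1{l(l-1)}}+X^{-\frac1{l(l-1)}}+X^{-\frac2{l(l-1)}}\Lambda^{-\frac2{l^2(l-1)}}\Bigr).
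\]
Here $\Lambda\le X^{-2}$, and the last term in parentheses equals $X^{-2\tau/(l^2(l-1))}$. Hence $h(\beta)\ll X^{1-1/(3l(l-1))+\eps}$. Since $3l(l-1)<m$, the lemma follows.
\end{proof}

\begin{lemma}\label{lemma3.2}
Let $\mathscr S$ be a subset of $[-X^{M-k},X^{M-k}]$ whose points are spaced at least $X^{-k}$ apart. Then
\[
\sum_{\beta\in\mathscr S}|h(\beta)|^{2m}\ll X^{2m}.
\]
\end{lemma}

\begin{proof}
Put $u=M(2M+1)$. We first show that
\begin{equation}\label{3.2}
\sum_{\beta\in\mathscr S}|h(\beta)|^{2u}\ll X^{2u+1/2+\eps}.
\end{equation}
Split $h$ into $O(X^{1/2})$ sums of the shape
\[
h_z(\beta)=\sum_{1\le x\le Z}e(\beta(z+x)^k),
\]
where $z$ is an integer with $z\asymp X$, and $Z\le X^{1/2}$. Write $S=h_z^u$. The Sobolev--Gallagher inequality gives
\[
\sum_{\beta\in\mathscr S}|S(\beta)|^2\ll X^k\int_{|\beta|\le 2X^{M-k}}\bigl(|S(\beta)|^2+X^{-2k}|S'(\beta)|^2\bigr)\d\beta .
\]
The sum $X^{-k}S'$ differs from $S$ only by bounded weights. We insert the kernel $(\sin(\pi\beta T)/(\pi\beta T))^2$, with $T=\frac14X^{k-M}$, and extend the integral to $\mathbb R$. This shows that the right hand side is $O(X^M\Xi)$, where $\Xi$ is the number of solutions of
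\[
\biggl|\sum_{i=1}^u\bigl((z+x_i)^k-(z+x_{u+i})^k\bigr)\biggr|\le X^{k-M}\qquad(1\le x_1,\ldots,x_{2u}\le Z).
\]

Given such a solution, put $b_l=\sum_{i=1}^u(x_i^l-x_{u+i}^l)$. Then $b_l\ll X^{l/2}$ and
\[
\biggl|\sum_{l=1}^k\binom klz^{k-l}b_l\biggr|\le X^{k-M}.
\]
Suppose that $1\le l<2M$. The terms of index exceeding $l$, and also the right hand side, are $O(X^{k-(l+1)/2})$. Once $b_1,\ldots,b_{l-1}$ are fixed, there are consequently $O(X^{(l-1)/2})$ possibilities for $b_l$. There are $O(X^M)$ possibilities for $b_{2M}$, and hence $O(X^{u/2-M+1/2})$ for $(b_1,\ldots,b_{2M})$. By the triangle inequality and Vinogradov's mean value theorem of degree $2M$ at its critical exponent $u$ (see \cite{BDG,Woo2019}), each such tuple arises from $O(X^{u/2+\eps})$ choices of the $x_i$. Thus $\Xi\ll X^{u-M+1/2+\eps}$, and
\[
\sum_{\beta\in\mathscr S}|h_z(\beta)|^{2u}\ll X^{u+1/2+\eps}.
\]
H\"older's inequality now gives \eqref{3.2}.

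By Lemma \ref{lemma3.1}, the points with $X^k|\beta|\le X^{1/m}$ satisfy $h(\beta)\ll X(1+X^k|\beta|)^{-1}$, and so contribute $O(X^{2m})$ to the sum in the lemma. At the remaining points $h(\beta)\ll X^{1-1/m}$. By \eqref{3.2}, their contribution is
\[
\ll X^{2m+1/2+\eps-2(m-u)/m}.
\]
This is acceptable, because $u\le m/4$.
\end{proof}

\section{Additive structure in sets of large values}
Let $\Gamma$ be a finite non-empty subset of $\mathbb R/\mathbb Z$, and let $r\in\mathbb N$. Choose $\gamma_1,\ldots,\gamma_{2r}$ independently and uniformly at random from $\Gamma$, and for $Y\ge 1$ put
\[
\xi=\gamma_1+\ldots+\gamma_r-\gamma_{r+1}-\ldots-\gamma_{2r},\qquad E_r(Y)=\Prob\bigl(\|\xi\|\le 1/Y\bigr).
\]
Thus $E_r(Y)$ is the normalised additive energy of $\Gamma$ at resolution $1/Y$. We also write
\begin{equation}\label{4.1}
F(n)=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}e(n\gamma),\qquad\text{so that}\qquad |F(n)|^{2r}=\E\,e(n\xi).
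\end{equation}

\begin{lemma}\label{lemma4.1}
Uniformly in $\beta\in\mathbb R$ and $Y\ge 1$, one has
\begin{equation}\label{4.2}
\Prob\bigl(\|\xi-\beta\|\le 1/Y\bigr)\ll E_r(Y).
\end{equation}
Moreover, when $1\le Y'\le Y$, one has
\begin{equation}\label{4.3}
E_r(Y')\ll (Y/Y')E_r(Y).
\end{equation}
\end{lemma}

\begin{proof}
Write $\xi=\eta-\eta'$, with $\eta$ and $\eta'$ independent and identically distributed. Divide $\mathbb R/\mathbb Z$ into $\lceil Y\rceil$ equal arcs, and let $\pi_i$ be the probability that $\eta$ lies in the $i$-th arc. Then $E_r(Y)\ge\sum_i\pi_i^2$. When $\|\xi-\beta\|\le 1/Y$, the difference of the indices of the arcs containing $\eta$ and $\eta'$ takes one of $O(1)$ values modulo $\lceil Y\rceil$. By Cauchy's inequality, each value has probability at most $\sum_i\pi_i^2$. This proves \eqref{4.2}. To obtain \eqref{4.3}, cover $[-1/Y',1/Y']$ by $O(Y/Y')$ intervals of length $1/Y$.
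\end{proof}

The next lemma improves on \eqref{4.3} when a Weyl sum is large throughout $\Gamma$. The point is that, wherever $\Gamma$ may lie, the only exponential sum to be estimated has its argument close to $0$.

\begin{lemma}\label{lemma4.2}
Let
\[
g(\alpha)=\sum_{X<x\le 2X}a(x)e(\alpha x^k),\qquad |a(x)|\le 1,
\]
and suppose that $W\ge 1$ and $|g(\gamma)|\ge X/W$ for all $\gamma\in\Gamma$. Then
\begin{equation}\label{4.4}
E_r(X^{k-M})\ll\min\{W^{4mr},X^M\}E_r(X^k).
\end{equation}
If in addition $W^{4r}\le X^{1/m}$, then
\begin{equation}\label{4.5}
E_r(X^{k-M})\ll W^{4r}E_r(X^k).
\end{equation}
\end{lemma}

\begin{proof}
Put $Y=X^k$ and $Y'=X^{k-M}$. The function $\Psi(\beta)=\max\{0,1-Y'\|\beta\|\}$ has an absolutely convergent Fourier series $\sum_nc(n)e(n\beta)$ with $c(n)\ge 0$. Let $\nu\in\{1,m\}$, and define
\[
G(n)=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}|g(\gamma)/X|^{2\nu}e(n\gamma),\qquad \Sigma=\sum_{n\in\mathbb Z}c(n)|G(n)|^{2r}.
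\]
On expanding the power, we find that
\[
\Sigma=\E\biggl(\Psi(\xi)\prod_{i=1}^{2r}|g(\gamma_i)/X|^{2\nu}\biggr)\ge W^{-4\nu r}\,\E\,\Psi(\xi).
\]
Furthermore, \eqref{4.3} gives $\E\,\Psi(\xi)\ge\frac12E_r(2Y')\gg E_r(Y')$.

For an upper bound, write $|h(\beta)/X|^{2\nu}=\sum_d\rho(d)e(d\beta)$. The coefficients $\rho(d)$ are non-negative, their sum is $O(1)$, and they majorise the Fourier coefficients of $|g(\beta)/X|^{2\nu}$. Hence
\[
|G(n)|\le\sum_d\rho(d)|F(n+d)|.
\]
By H\"older's inequality and \eqref{4.1},
\[
\Sigma\ll\sum_n\sum_dc(n)\rho(d)|F(n+d)|^{2r}=\E\bigl(\Psi(\xi)|h(\xi)/X|^{2\nu}\bigr).
\]
On comparing the two bounds, we obtain
\begin{equation}\label{4.6}
E_r(Y')\ll W^{4\nu r}\,\E\bigl(\Psi(\xi)|h(\xi)/X|^{2\nu}\bigr).
\end{equation}

Divide $[-1/Y',1/Y']$ at the integer multiples of $1/Y$. By \eqref{4.2}, the probability that $\xi$ lies in any one of the resulting intervals is $O(E_r(Y))$. Take $\nu=m$, and apply Lemma \ref{lemma3.2} to points at which $|h|$ is largest in each interval, treating alternate intervals separately. The expectation in \eqref{4.6} is then seen to be $O(E_r(Y))$. Together with \eqref{4.3}, this proves \eqref{4.4}.

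Next take $\nu=1$. The same dissection, combined with Lemma \ref{lemma3.1}, gives
\[
E_r(Y')\ll W^{4r}\bigl(E_r(Y)+X^{-2/m}E_r(Y')\bigr).
\]
When $W^{4r}\le X^{1/m}$, the last term may be absorbed on the left hand side, and \eqref{4.5} follows.
\end{proof}

We now apply this lemma along a sparse sequence of diminishing ranges. Put
\begin{equation}\label{4.7}
t=\lceil 2M^{-1}k\log k\rceil,\qquad X_j=P^{(1-M/k)^j}\quad(0\le j\le t),
\end{equation}
so that
\begin{equation}\label{4.8}
X_0=P,\qquad X_{j+1}^k=X_j^{k-M},\qquad X_t^k\le P^{1/k}.
\end{equation}
For $0\le j<t$, let
\begin{equation}\label{4.9}
g_j(\alpha)=\sum_{X_j<x\le 2X_j}a_j(x)e(\alpha x^k),
\end{equation}
where the $a_j(x)$ are any complex numbers of modulus at most $1$. Finally, put
\begin{equation}\label{4.10}
L=\Bigl\lceil m\Bigl(\frac{\log M}{\log 2}+3\Bigr)\Bigr\rceil .
\end{equation}
The exponent $4mr$ in \eqref{4.4} is too large to be used at every step. For a given $j$, however, it is needed only in a short range of values of $r$, and its effect can be removed by averaging over $r$.

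\begin{lemma}\label{lemma4.3}
Suppose that $W_j\ge 1$ and $|g_j(\gamma)|\ge X_j/W_j$ for all $\gamma\in\Gamma$ and $0\le j<t$. Then there is an integer $r$, with $2\le r\le 2^L$, for which
\[
E_r(P^k)\gg P^{-1/k}(W_0W_1\cdots W_{t-1})^{-8r}.
\]
\end{lemma}

\begin{proof}
Write $w_j=\log W_j$ and $y_j=\log X_j$, and define
\[
d_j(r)=\begin{cases}4rw_j,&\text{when $4mrw_j\le y_j$},\\ \min\{4mrw_j,My_j\},&\text{otherwise}.\end{cases}
\]
By Lemma \ref{lemma4.2} and \eqref{4.8}, we have
\[
E_r(X_{j+1}^k)\ll\exp(d_j(r))E_r(X_j^k)\qquad(0\le j<t).
\]
Also $E_r(1)=1$, so that \eqref{4.3} gives $E_r(X_t^k)\gg P^{-1/k}$. Thus, for $r\le 2^L$,
\begin{equation}\label{4.11}
E_r(P^k)\gg P^{-1/k}\exp\Bigl(-\sum_{0\le j<t}d_j(r)\Bigr).
\end{equation}

Fix $j$, and consider the values $r=2^i$ with $1\le i\le L$. Those with $4mrw_j\le y_j$ have $d_j(r)/r=4w_j$. If there are others, let $r_0$ be the least of them. Then $y_j/r_0<4mw_j$, and so for $r=2^lr_0$, with $l\ge 0$, we have
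\[
d_j(r)/r\le 4mw_j\min\{1,2^{-l}M\}.
\]
The sum of these minima over $l\ge 0$ is at most $3+(\log M)/\log 2$. By \eqref{4.10}, it follows that
\[
\sum_{i=1}^L2^{-i}d_j(2^i)\le 4Lw_j+4Lw_j=8Lw_j.
\]
On summing over $j$, we see that for some $r=2^i$ with $1\le i\le L$ one has $\sum_jd_j(r)\le 8r\sum_jw_j$. The lemma now follows from \eqref{4.11}.
\end{proof}

\section{Mean values over sparse diminishing ranges}
We combine Lemmata \ref{lemma2.1} and \ref{lemma4.3}, retaining the notation \eqref{3.1} and \eqref{4.7}--\eqref{4.10}.

\begin{theorem}\label{theorem5.1}
Let $\kappa$ be an improving exponent for $k$, and put $v=\lceil\kappa L\rceil$. Then
\[
\int_0^1|g_0(\alpha)|^{2v}\prod_{0\le j<t}|g_j(\alpha)|^{16}\d\alpha\ll P^{2v-k+1/k+\eps}\prod_{0\le j<t}X_j^{16}.
\]
\end{theorem}

\begin{proof}
Put $N=\lceil(v+8t)(2P)^k\rceil+1$, so that $N\asymp P^k$. The integrand is a trigonometric polynomial of degree less than $N$. The integral is therefore its average over the $N$ points $a/N$ of $\mathbb R/\mathbb Z$. Points at which $|g_j|\le X_jP^{-k}$ for some $j$ make an acceptable contribution. The others fall into $O((\log P)^t)$ sets $\Gamma$, on each of which
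\[
X_j/W_j\le|g_j(\gamma)|\le 2X_j/W_j\qquad(0\le j<t)
\]
for certain numbers $W_j\ge 1$. Write $V=W_0W_1\cdots W_{t-1}$. It suffices to prove, for each non-empty set of this kind, that
\begin{equation}\label{5.1}
|\Gamma|\ll P^{1/k+\eps}W_0^{2v}V^{16}.
\end{equation}

Let $r$ be the integer supplied by Lemma \ref{lemma4.3}, and put $D=P^{1/k}V^{8r}$. Since $\xi$ is a multiple of $1/N$, it follows from \eqref{4.1} and \eqref{4.3} that
\[
\frac1N\sum_{n=1}^N|F(n)|^{2r}=\Prob(\xi=0)=E_r(2N)\gg E_r(P^k)\gg D^{-1}.
\]
Let $\mathscr B$ be the set of integers $n\in[1,N]$ for which $|F(n)|^{2r}$ is at least half this average. As $|F(n)|\le 1$, we have
\begin{equation}\label{5.2}
|\mathscr B|\gg P^k/D\qquad\text{and}\qquad|F(n)|\gg D^{-1/(2r)}\quad(n\in\mathscr B).
\end{equation}
Define
\[
\Theta(\alpha)=\sum_{n\in\mathscr B}\frac{\overline{F(n)}}{|F(n)|}\,e(\alpha n).
\]
The average of $\Theta$ over $\Gamma$ is $\sum_{n\in\mathscr B}|F(n)|$. By \eqref{5.2} and Cauchy's inequality, together with the lower bound for $|g_0|$ on $\Gamma$, we deduce that
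\begin{equation}\label{5.3}
\sum_{\gamma\in\Gamma}|\Theta(\gamma)|^2|g_0(\gamma)|^{2v}\gg|\Gamma|\,|\mathscr B|^2D^{-1/r}(P/W_0)^{2v}.
\end{equation}

The frequencies of $\Theta g_0^v$ are $O(P^k)$, and the points of $\Gamma$ are spaced at least $1/N$ apart. We apply the large sieve, and then use orthogonality to replace all coefficients by $1$. In this way, the left hand side of \eqref{5.3} is seen to be
\[
\ll P^k\int_0^1\biggl|\sum_{n\in\mathscr B}e(\alpha n)\biggr|^2|f(\alpha;2P)|^{2v}\d\alpha .
\]
Our choice of $v$ ensures that $(1-1/\kappa)^v\le{\rm e}^{-L}\le 1/r$. By Lemma \ref{lemma2.1} and \eqref{5.2}, the last expression is therefore $O(P^{2v+\eps}|\mathscr B|^2D^{1/r})$. A comparison with \eqref{5.3} gives
\[
|\Gamma|\ll P^\eps W_0^{2v}D^{2/r}=P^{2/(kr)+\eps}W_0^{2v}V^{16}.
\]
Since $r\ge 2$, this proves \eqref{5.1}, and with it the theorem.
\end{proof}

\section{Consequences for the Waring and Waring--Goldbach problems}
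It remains to insert our mean values into the circle method. Let $\grM(Q)$ be the set of $\alpha\in[0,1)$ such that $|q\alpha-a|\le QP^{-k}$ for some coprime integers $a$ and $q$ with $0\le a\le q\le Q$. We write $\grm(Q)$ for its complement in $[0,1)$.

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
Put $P=n^{1/k}$, $Q=P/(2k)$ and $u=\lceil\kappa\log(k^2/2)\rceil$, and suppose that $s\ge 2u+2k-2$. By \cite[Theorem 4.4]{Vau1997}, the integral of $f(\alpha;P)^se(-n\alpha)$ over $\grM(Q)$ equals the expected main term, with an error $o(P^{s-k})$.

When $\alpha\in\grm(Q)$, Dirichlet's theorem supplies coprime $a$ and $q$ with $|\alpha-a/q|\le q^{-2}$ and $Q<q\le P^k/Q$. Hence \cite[Theorem 5]{Bou} gives
\[
f(\alpha;P)\ll P^{1+\eps}\bigl(q^{-1}+P^{-1}+qP^{-k}\bigr)^{\frac1{k(k-1)}}\ll P^{1-\frac1{k(k-1)}+\eps}.
\]
We apply this bound to $2k-2$ of the generating functions, Theorem \ref{theorem1.1} to $2u$ of them, and the trivial bound to the rest. This yields
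\[
\int_{\grm(Q)}|f(\alpha;P)|^s\d\alpha\ll P^{s-k+\Delta_u-2/k+\eps}.
\]
Here $\Delta_u<k{\rm e}^{-u/\kappa}\le 2/k$, so the minor arcs contribute $o(P^{s-k})$. The theorem follows, since $2u+2k-2\le 2\kappa\log(k^2/2)+2k$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.3}]
Since $H(k)$ is finite for every $k$, we may suppose that $k$ is large. In \eqref{4.9}, take each $a_j$ to be the indicator function of the primes, and put $Q=P^{1/10}$.

We require two known estimates. By \cite[\S2]{KW2016}, there is an absolute constant $c>0$ such that
\begin{equation}\label{6.1}
\sup_{\alpha\in\grm(Q)}|g_0(\alpha)|\ll P^{1-c/k^2}.
\end{equation}
By \cite[Theorem 2]{Kum}, there is a constant $c_1$ such that, on the arc of $\grM(Q)$ about $a/q$,
\begin{equation}\label{6.2}
g_0(\alpha)\ll\frac{q^\eps P(\log P)^{c_1}}{(q+P^k|q\alpha-a|)^{1/2}}+Q^{1/2}P^{11/20+\eps}.
\end{equation}
For our value of $Q$, the second term in \eqref{6.2} is dominated by the first.

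Let $v$ be as in Theorem \ref{theorem5.1}, and put
\[
s=16t+2v+\lceil 2k/c\rceil+3k,\qquad s_0=s-16(t-1).
\]
Let $n$ be large, with $n\equiv s\pmod K$, and define $P$ by $n=s_0(3P/2)^k$. Write
\[
\mathscr F(\alpha)=g_0(\alpha)^{s_0}\prod_{1\le j<t}g_j(\alpha)^{16},\qquad\mathscr X=P^{s_0-k}\prod_{1\le j<t}X_j^{16}.
\]
The integral of $\mathscr F(\alpha)e(-n\alpha)$ over $[0,1)$ counts representations of $n$ as the sum of $s$ $k$-th powers of primes, and we show that it is positive.

By Theorem \ref{theorem5.1}, and by \eqref{6.1} applied to $\lceil 2k/c\rceil$ further factors $g_0$, we have
\[
\int_{\grm(Q)}|\mathscr F(\alpha)|\d\alpha\ll\mathscr XP^{1/k-2/k+\eps}.
\]
Next put $U=(\log P)^B$, where $B$ is sufficiently large in terms of $s$. The set $\grM(2T)$ has measure $O(T^2P^{-k})$. A dyadic dissection, with \eqref{6.2} applied to five factors $g_0$, therefore gives
\[
\int_{\grM(Q)\setminus\grM(U)}|\mathscr F(\alpha)|\d\alpha\ll\mathscr X(\log P)^{5c_1}U^{-1/3}\ll\mathscr X(\log P)^{-s-1}.
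\]

Each $X_j$ is a fixed positive power of $P$. For $\alpha=a/q+\beta\in\grM(U)$, the Siegel--Walfisz theorem therefore shows, for some $c_2>0$, that
\[
g_j(\alpha)=\varphi(q)^{-1}S^*(q,a)V_j(\beta)+O\bigl(X_j\exp(-c_2\sqrt{\log P})\bigr),
\]
where
\[
S^*(q,a)=\sum_{\substack{1\le x\le q\\ (x,q)=1}}e(ax^k/q),\qquad V_j(\beta)=\int_{X_j}^{2X_j}\frac{e(\beta x^k)}{\log x}\d x .
\]
We have $S^*(q,a)\ll q^{1/2+\eps}$ and $V_j(\beta)\ll X_j(\log P)^{-1}(1+X_j^k|\beta|)^{-1}$. These bounds allow us to complete the sum over $q$ and the integral over $\beta$, and we obtain
\[
\int_{\grM(U)}\mathscr F(\alpha)e(-n\alpha)\d\alpha=\grS^*(n)J(n)+O\bigl(\mathscr X(\log P)^{-s-1}\bigr),
\]
in which
\begin{align*}
\grS^*(n)&=\sum_{q=1}^\infty\sum_{\substack{1\le a\le q\\ (a,q)=1}}\bigl(\varphi(q)^{-1}S^*(q,a)\bigr)^se(-na/q),\\
J(n)&=\int_{-\infty}^\infty V_0(\beta)^{s_0}\prod_{1\le j<t}V_j(\beta)^{16}\,e(-n\beta)\d\beta .
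\end{align*}
Since $s>3k$ and $n\equiv s\pmod K$, one has $\grS^*(n)\gg 1$ by \cite[Theorem 12]{Hua}. The $k$-th powers of the variables with $j\ge 1$ have sum $o(P^k)$, and $n/P^k$ is a fixed interior point of $[s_0,2^ks_0]$. Fourier inversion therefore gives $J(n)\gg\mathscr X(\log P)^{-s}$.

On collecting these estimates, we conclude that $n$ has $\gg\mathscr X(\log P)^{-s}$ representations, so that $H(k)\le s$. By \eqref{3.1}, \eqref{4.7} and \eqref{4.10}, and since $\kappa\ge k$, the number $s$ is at most an absolute constant times $M^{-1}k\log k+\kappa M^2\log M$.
\end{proof}

\begin{proof}[The proof of Corollary \ref{corollary1.4}]
By \eqref{1.2} we may take $\kappa=k$, and the first bound is then Theorem \ref{theorem1.2}. For the second we may suppose that $k$ is large, and apply Theorem \ref{theorem1.3} with $M=\lceil(\log k/\log\log k)^{1/3}\rceil$.
\end{proof}

\end{document}
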